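# Finite energy suffices: well-posedness of the homogeneous Boltzmann system for gas mixtures, with or without angular cutoff

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the spatially homogeneous Boltzmann system for a mixture of monatomic gases with arbitrary masses and arbitrary exponents $\gamma_{ij}\ge0$. The angular kernels need only have a finite first moment in the deflection angle. For every initial measure of finite mass and energy, we prove that there is exactly one energy-conserving weak solution. The flow is Lipschitz for a transport cost, with constants that depend on the data only through the number densities and the energy. This removes the extra moments and the angular cutoff from the theorem of Gamba and Pavić-Čolić, and from its later improvement by Alonso, Gamba and Pavić-Čolić. For hard potentials without cutoff, uniqueness under finite energy alone appears to be new even for a single gas.

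## 1. Introduction

### 1.1. The equation

Let $d\ge2$, and consider $I\ge1$ species with masses $m_1,\dots,m_I>0$. Let a particle of species $i$ have velocity $v$ and a particle of species $j$ have velocity $v_*$. Write $u=v-v_*=|u|\hat u$, where $\hat u$ is any unit vector if $u=0$. For $\theta\in(0,\pi)$ and a unit vector $\omega\perp\hat u$, put $\sigma=\cos\theta\,\hat u+\sin\theta\,\omega$ and

$$
v'=v+\frac{m_j}{m_i+m_j}|u|(\sigma-\hat u),\qquad v_*'=v_*-\frac{m_i}{m_i+m_j}|u|(\sigma-\hat u).
$$

This collision occurs at rate $|u|^{\gamma_{ij}}\beta_{ij}(d\theta)\,d\omega$. Here $d\omega$ is the uniform probability on the unit sphere of $\hat u^\perp$, and $\beta_{ij}$ is a nonnegative Borel measure on $(0,\pi)$. Our only assumption is

$$
\gamma_{ij}=\gamma_{ji}\ge0,\qquad \beta_{ij}=\beta_{ji},\qquad \int\theta\,\beta_{ij}(d\theta)<\infty. \tag{H}
$$

A kernel $|u|^{\gamma_{ij}}b_{ij}(\cos\theta)\,d\sigma$ corresponds to $\beta_{ij}=|S^{d-2}|\,b_{ij}(\cos\theta)\sin^{d-2}\theta\,d\theta$. *Angular cutoff* means that every $\beta_{ij}$ is finite. Assumption (H) also allows $\beta_{ij}\sim\theta^{-1-\nu}d\theta$ with $\nu<1$. In dimension three it therefore covers hard spheres and all inverse power laws of hard or Maxwellian type, for which $\nu\le1/2$.

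Let $\mathcal A=\{(i,j):\beta_{ij}\ne0\}$, and set $\gamma_{ij}=0$ outside $\mathcal A$. Put

$$
\bar\gamma=\max_{i,j}\gamma_{ij},\qquad \gamma_*=\min_i\max_j\gamma_{ij},\qquad \langle v\rangle_i=(1+m_i|v|^2)^{1/2}.
$$

For a tuple of measures $F=(f_i)$ and a tuple of functions $\phi=(\phi_i)$, write $\langle F,\phi\rangle=\sum_i\int\phi_i\,df_i$. Let $\chi^k=(\langle\cdot\rangle_i^k)_i$ and $M_k(F)=\langle F,\chi^k\rangle$. Let $L^1_k$ be the $L^1$ space with weight $\chi^k$. Let $\mathcal M$ be the set of tuples of nonnegative measures on $\mathbb R^d$ with $M_2(F)<\infty$ and number densities $n_i=f_i(\mathbb R^d)>0$.

The collision operator is defined by

$$
\Delta\phi=\phi_i(v')+\phi_j(v_*')-\phi_i(v)-\phi_j(v_*),\qquad
L_{ij}\phi(v,v_*)=|u|^{\gamma_{ij}}\iint\Delta\phi\,d\omega\,\beta_{ij}(d\theta),
$$

$$
\langle Q(F),\phi\rangle=\frac12\sum_{(i,j)\in\mathcal A}\iint L_{ij}\phi(v,v_*)\,f_i(dv)f_j(dv_*).
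$$

Note that $L_{ij}\phi(v,v_*)=L_{ji}\phi(v_*,v)$. Put $\kappa_{ij}(r)=r^{\gamma_{ij}}\int\min(1,\theta r)\,\beta_{ij}(d\theta)$.

**Definition.** A *weak solution* is a narrowly continuous family $F_t=(f_{i,t})\in\mathcal M$, $t\ge0$, with $M_2(F_t)$ locally bounded, such that for all $T>0$

$$
\int_0^T\sum_{i,j}\iint\kappa_{ij}(|v-v_*|)\,f_{i,t}(dv)f_{j,t}(dv_*)\,dt<\infty \tag{1.1}
$$

and, for every bounded Lipschitz $\phi$,

$$
\langle F_T,\phi\rangle=\langle F_0,\phi\rangle+\int_0^T\langle Q(F_t),\phi\rangle\,dt. \tag{1.2}
$$

It is *conservative* if $M_2(F_t)\le M_2(F_0)$ for all $t$.

Condition (1.1) makes the integrals in (1.2) absolutely convergent. It holds automatically if $\bar\gamma\le1$, and in the cutoff case if $\bar\gamma\le2$. Under (1.1), dominated convergence shows that it is enough to test (1.2) against $C_c^\infty$ functions.

### 1.2. Previous results

**Mixtures.** Gamba and Pavić-Čolić [GP, Theorem 2.3] proved existence and uniqueness with cutoff, for $d=3$ and $\gamma_{ij}\in(0,1]$. Their $L^1$ data have a moment of order $k_*\ge2+2\bar\gamma$, where $k_*$ depends on the kernels and the mass ratios.

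The best result we know is due to Alonso, Gamba and Pavić-Čolić [AGP], who also treat polyatomic species. They assume cutoff, $\gamma_{ij}\in[0,2]$, $\gamma_*>0$, and $L^1$ data with a moment of order greater than $2+\bar\gamma-\gamma_*$. Without cutoff, Alonso and Orf [AO] proved a priori estimates and left the Cauchy problem aside.

**A single gas.** For hard potentials with cutoff, finite mass and energy suffice. This is due to Mischler and Wennberg [MW], and to Lu and Mouhot [LM] for measures. For Maxwell molecules without cutoff, see Tanaka [T] and Toscani and Villani [TV].

For hard potentials without cutoff, finite-energy solutions exist [LM], but the uniqueness theorems assume more:

- Desvillettes and Mouhot [DM] assume weighted $W^{1,1}$ regularity.
- Fournier and Mouhot [FM] assume an exponential moment.
- Heydecker [H] assumes a moment of order greater than $p_0+2$, where $p_0$ depends on the kernel and may be large. His kernels have $\gamma\le1$ and $\nu<1$, and satisfy a convexity condition.

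### 1.3. The new result

Let $F,G\in\mathcal M$ have the same number densities, and let $\Pi(f_i,g_i)$ be the set of couplings of $f_i$ and $g_i$. Define

$$
\mathcal T_p(F,G)=\sum_i\inf_{\pi\in\Pi(f_i,g_i)}\int\min\Big\{(1+|v|+|w|)^2,\ (1+|v|+|w|)^p|v-w|\Big\}\,\pi(dv,dw).
$$

This quantity is finite. The integrand dominates both $|v-w|$ and $|v-w|^2$, so $\mathcal T_p$ controls the Wasserstein distances of orders one and two.

**Theorem.** *Assume* (H).

**(a) Existence and uniqueness.** *For every $F_0\in\mathcal M$ there is exactly one conservative weak solution starting from $F_0$. It conserves each number density, the total momentum and the total energy.*

**(b) Stability.** *Let $1<p<2$ satisfy $(p-1)\bar\gamma<2$. Let $F,G$ be conservative weak solutions with the same number densities $n_i$, and with $M_2(F_0),M_2(G_0)\le E$. Then*

$$
\mathcal T_p(F_t,G_t)\le Ce^{Ct}\,\mathcal T_p(F_0,G_0)\qquad(t\ge0),
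$$

*where $C$ depends only on $d$, $p$, the masses, the kernels, the $n_i$ and $E$.*

**(c) Moments.** *If $\gamma_*>0$, then $M_k(F_t)\le C_k\big(1+t^{-(k-2)/\gamma_*}\big)$ for all $k>2$ and $t>0$.*

**(d) Densities.** *In the cutoff case, if $F_0\in L^1_2$, then $F\in C([0,\infty);L^1_2)$. If also $\gamma_*>0$, then $F\in C^1((0,\infty);L^1_k)$ for every $k\ge0$.*

Parts (a) and (b) are the main results. They go beyond the results above in three ways.

1. For monatomic mixtures with cutoff, they remove the extra moment and the conditions $\bar\gamma\le2$ and $\gamma_*>0$ from [AGP]. They also allow measure data.
2. For mixtures with hard potentials and no cutoff, they give what is to our knowledge the first well-posedness theorem for general data.
3. For $I=1$, they replace the moment assumptions of [FM] and [H] by finite energy. They require no regularity, convexity or positivity of the angular kernel.

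A priori estimates of type (c) are known [AGP, AO]. We include (c) and (d) so that the theorem contains that of [GP].

The energy condition in (a) cannot be dropped, by Wennberg's example for a single gas [W]. We do not treat soft potentials, singularities with $\nu\ge1$, or polyatomic species.

### 1.4. Method

The proof uses several known ideas.

- Coupling two collisions by a rotation goes back to Tanaka [T]; see also [FM].
- Heydecker [H] observed that a weight in a transport cost produces a negative Povzner term. Fournier and Heydecker [FH] used a truncated weighted cost for the Landau equation with more than two moments.
- The cancellation given by the energy weight, and the fact that the energy of a weak solution cannot decrease, come from the cutoff theory [MW, L].

The new ingredient is the choice of the two branches of the cost. The first branch has the size of the energy, so no higher moment is needed. The second has homogeneity $p+1>2$, so it is dissipated. Since $p<2$, the Gronwall coefficient involves only moments of order $q+\gamma_{ij}$ with $q<2$. Unlike moments of order $2+\gamma_{ij}$, these are integrable in time down to $t=0$ for every finite-energy solution.

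**Conventions.** The positive constants $c,C,K$ may depend on $d$, the masses, the kernels and the exponents $k,p,q$. In estimates involving measures they may also depend on the $n_i$ and on a bound for $M_2$. They do not depend on the parameters $N$ and $\varepsilon$ introduced below, unless indicated. When $(i,j)$ is fixed, we write $\gamma,\beta,L,\kappa$ without indices, and

$$
X=\langle v\rangle_i,\quad Y=\langle v_*\rangle_j,\quad X'=\langle v'\rangle_i,\quad Y'=\langle v_*'\rangle_j,\quad Z=\max(X,Y).
$$

## 2. Geometry of collisions

Fix $(i,j)$ and set

$$
s=\frac{2\sqrt{m_im_j}}{m_i+m_j}\sin\frac\theta2,\qquad a=\sqrt{1-s^2}.
$$

Both numbers lie in $(0,1)$ and are symmetric in $i,j$. Also $s\le\theta/2$.

**Lemma 1.**

(i) *Let $(v,v_*)$ and $(w,w_*)$ be two pairs of velocities, and let $y=w-w_*=|y|\hat y$. There is a rotation $R$ with $R\hat u=\hat y$ that has the following property. Collide the first pair with parameters $(\theta,\omega)$ and the second with $(\theta,R\omega)$. Then $\delta=\sqrt{m_i}\,|v-w|$, $\delta_*=\sqrt{m_j}\,|v_*-w_*|$ and their values after the collision satisfy*

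$$
\delta'\le a\delta+s\delta_*,\qquad \delta_*'\le s\delta+a\delta_*.
$$

(ii) *In every collision, $X'^2+Y'^2=X^2+Y^2$ and*

$$
|aX-sY|\le X'\le aX+sY,\qquad |sX-aY|\le Y'\le sX+aY.
$$

*Proof.* (i) Let $R$ rotate $\hat u$ to $\hat y$ in a plane containing both, and fix the orthogonal complement. Put $P=|u|\,\mathrm{Id}-|y|R$. On that plane, $P$ is a similarity of ratio $|P\hat u|=|u-y|$. On the complement it is multiplication by $|u|-|y|$. Hence $\|P\|=|u-y|$.

Let $\mu=m_j/(m_i+m_j)$ and $b=s\sqrt{m_j/m_i}$. Direct computation gives

$$
|\mu(\sigma-\hat u)|=b,\qquad |\hat u+\mu(\sigma-\hat u)|=a.
$$

In particular $a+b\ge1$. Put $z=v-w$, $z_*=v_*-w_*$ and $z'=v'-w'$. Then $z-z_*=u-y$, and

$$
z'-z=P\big(\mu(\sigma-\hat u)\big),\qquad z'-z_*=P\big(\hat u+\mu(\sigma-\hat u)\big).
$$

Ptolemy's inequality for the four points $0,z,z',z_*$ gives

$$
|z'|\,|z-z_*|\le|z|\,|z'-z_*|+|z_*|\,|z'-z|\le(a|z|+b|z_*|)\,|z-z_*|.
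$$

Thus $|z'|\le a|z|+b|z_*|$ when $z\ne z_*$. When $z=z_*$, we have $z'=z$ and the same bound follows from $a+b\ge1$.

Multiplying by $\sqrt{m_i}$ gives the first inequality. Exchanging the two colliding particles replaces $(\hat u,\hat y,\omega)$ by their negatives and leaves $R$ unchanged. This gives the second.

(ii) The identity is conservation of energy. Let $\xi=\sqrt{m_i}|v|$ and $\xi_*=\sqrt{m_j}|v_*|$. Part (i) with $w=w_*=0$ gives $\xi'\le a\xi+s\xi_*$. Since $a+s\ge1$,

$$
X'=|(1,\xi')|\le|a(1,\xi)+s(1,\xi_*)|\le aX+sY.
$$

Likewise $Y'\le sX+aY$. The lower bounds follow from conservation of energy and the identities $(aX\mp sY)^2+(sX\pm aY)^2=X^2+Y^2$. ∎

We will also use the elementary bounds

$$
X',Y'\le2Z,\qquad |u|\le CZ,\qquad |v'-v|+|v_*'-v_*|\le\theta|u|. \tag{2.1}
$$

For $k\ge1$ they imply, uniformly in $A\in(0,\infty]$,

$$
|\Delta(\chi^k\wedge A)|\le C\theta Z^k. \tag{2.2}
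$$

Finally, since $X\le\sqrt{m_i}|u|+CY$, there is $K_0\ge1$ such that

$$
|u|\ge cX\qquad\text{if }X\ge K_0Y. \tag{2.3}
$$

## 3. Moment estimates

Fix $N_0\ge1$ such that $\beta_{ij}((1/N_0,\pi))>0$ for all $(i,j)\in\mathcal A$. For $N\in[N_0,\infty]$, define $L^N$ and $Q^N$ by replacing $|u|^\gamma$ with $(|u|\wedge N)^\gamma$ and restricting $\beta$ to $(1/N,\pi)$. The case $N=\infty$ is the original equation. Put

$$
J_k^N(F)=\sum_{(i,j)\in\mathcal A}\int(\langle v\rangle_i\wedge N)^{\gamma_{ij}}\langle v\rangle_i^k\,f_i(dv),\qquad J_k=J_k^\infty.
$$

We need a Povzner inequality on both sides of $k=2$.

**Lemma 2.** *Let $k>1$, $k\ne2$, and $\eta=\operatorname{sgn}(2-k)$. There is $K\ge K_0$ such that, for $(i,j)\in\mathcal A$,*

$$
\eta\,L^N\chi^k(v,v_*)\ge c\,(X\wedge N)^\gamma X^k\qquad\text{if }X\ge KY. \tag{3.1}
$$

*If $F\in\mathcal M$, $M_2(F)\le E$ and $J_k^N(F)<\infty$, then*

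$$
\eta\,\langle Q^N(F),\chi^k\rangle\ge cJ_k^N(F)-C. \tag{3.2}
$$

*Proof.* If $A,B\ge0$ and $|A-B|\le r\le A+B$, the mean value theorem gives

$$
|r^k-A^k-B^k|\le C\max(A,B)^{k-1}\min(A,B).
$$

Assume $Y\le X$, and apply this to $X'$ and $Y'$ using Lemma 1(ii). For $X'$ the error is at most $CsX^{k-1}Y$. For $Y'$ it is at most $CsXY^{k-1}$ if $sX\le Y$, and at most $C(sX)^{k-1}Y$ otherwise. In the latter case, $(sX)^{k-1}Y$ is at most $sXY^{k-1}$ for $k<2$, and at most $sX^{k-1}Y$ for $k>2$. Since also $|a^k+s^k-1|\le Cs$, we get

$$
\big|\Delta\chi^k-(a^k+s^k-1)X^k\big|\le C\theta X^k(Y/X)^{\min(1,k-1)}.
$$

Because $a^2+s^2=1$, we have $\eta(a^k+s^k-1)>0$. Its $\beta$-integral over $(1/N,\pi)$ is at least its integral over $(1/N_0,\pi)$, which is positive. Taking $K$ large and using (2.3) proves (3.1).

Let $\zeta(r)=(r\wedge N)^\gamma r^k$. By (2.2), $|L^N\chi^k|\le C\zeta(Z)$. Together with (3.1), this gives $\eta L^N\chi^k\ge\zeta(X)(2c-CY/X)$ for all $Y\le X$, with new constants. Since $\zeta$ is increasing, symmetry gives, for all $v,v_*$,

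$$
\eta L^N\chi^k\ge\zeta(X)(c-CY/X)+\zeta(Y)(c-CX/Y).
$$

The integral of the first term against $f_j(dv_*)$ is at least

$$
\zeta(X)(cn_j-CE/X)\ge\tfrac12cn_j\,\zeta(X)-C'.
$$

The second term is treated in the same way, and (3.2) follows. ∎

**Lemma 3.** *Let $F$ be a weak solution and let $1<q<2$. Then:*

- *the number densities and the total momentum are conserved;*
- *$M_2(F_t)\ge M_2(F_0)$ for all $t$;*
- *$J_q(F_t)$ is locally integrable on $[0,\infty)$, and (1.2) holds for $\phi=\chi^q$.*

*If $F$ is conservative and $M_2(F_0)\le E$, then $M_2(F_t)$ is constant and*

$$
\int_0^TJ_q(F_t)\,dt\le C(1+T). \tag{3.3}
$$

*Proof.* Taking each $\phi_i$ constant shows that the $n_i$ are conserved. Fix $T$. Let $\Gamma$ be the measure on collisions during $[0,T]$ whose $(i,j)$ component is

$$
\tfrac12|u|^{\gamma_{ij}}\,dt\,f_{i,t}(dv)f_{j,t}(dv_*)\,\beta_{ij}(d\theta)\,d\omega.
$$

Then (1.2) reads $\langle F_T-F_0,\phi\rangle=\int\Delta\phi\,d\Gamma$. Choose $\rho$ such that $f_{j,t}(\{Y\le\rho\})\ge n_j/2$ for all $j$ and all $t\le T$.

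*Step 1: the function $\Xi=\min(X,Y)^2\min(1,\theta Z)$ is $\Gamma$-integrable.* The function $\kappa$ is nondecreasing, and $\kappa(Ar)\le A^{1+\gamma}\kappa(r)$ for $A\ge1$. If $Y\le\rho$, then $X\le C\max(1,|u|)$, so $\kappa(X)\le C(1+\kappa(|u|))$. Hence (1.1) implies

$$
\int_0^T\!\!\int\kappa_{ij}(X)\,f_{i,t}(dv)\,dt<\infty.
$$

On the other hand, $|u|^\gamma\int\Xi\,d\beta\le C\big(Y^2\kappa(X)+X^2\kappa(Y)\big)$, and $M_2$ is bounded on $[0,T]$. This proves the claim.

*Step 2: for $1<k\le2$ and $A>0$, we have $\Delta(\chi^k\wedge A)\ge-\Xi$.* Assume $Y\le X$. The function $\psi(x)=x^{k/2}\wedge A$ is concave, nondecreasing and $1$-Lipschitz on $[1,\infty)$. Therefore

$$
g(x)=\psi(x)+\psi(X^2+Y^2-x)
$$

is nondecreasing and $1$-Lipschitz on $[1,(X^2+Y^2)/2]$.

Let $x'=\min(X',Y')^2$. Lemma 1(ii) gives $x'\ge Y^2-2asXY\ge Y^2-\theta XY$. Thus

$$
\Delta(\chi^k\wedge A)=g(x')-g(Y^2)\ge-(Y^2-x')_+\ge-\min(Y^2,\theta XY)\ge-\Xi.
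$$

*Step 3: conclusion.* The functions $\chi^k\wedge A$ are bounded and Lipschitz. Let $A\to\infty$. By Steps 1 and 2 and Fatou's lemma, $\Delta\chi^k\in L^1(\Gamma)$ and

$$
\int\Delta\chi^k\,d\Gamma\le M_k(F_T)-M_k(F_0).
$$

For $k=2$ the left side vanishes, so $M_2(F_T)\ge M_2(F_0)$.

For $k=q$, restrict the integral to $\{Y\le\rho,\ X\ge K\rho\}$ and use (3.1). This gives $\int_0^TJ_q(F_t)\,dt<\infty$. By (2.2) and dominated convergence, (1.2) holds for $\chi^q$. The same truncation argument applies to the components of $(m_iv)_i$ and gives conservation of momentum.

Finally, integrating (3.2) in time gives $c\int_0^TJ_q\,dt\le M_q(F_T)+CT$. For a conservative solution this is (3.3). ∎

## 4. Existence

Fix $F_0\in\mathcal M$ and $q\in(1,2)$. For finite $N$ the total collision rate is bounded. Let $\|\cdot\|_k$ be the total variation norm with weight $\chi^k$. Then $Q^N$ is a bounded quadratic map for this norm, and

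$$
\|Q^N(F)\|_k\le C_{N,k}\|F\|_0\|F\|_k.
$$

Picard iteration gives a local solution $F^N$ of $\partial_tF=Q^N(F)$ with initial value $F_0$. It is nonnegative, as one sees by adding a large multiple of $F$ to both sides before iterating. It conserves the $n_i$ and $M_2$, so it is global. It also propagates any finite moment of $F_0$.

By (3.2), uniformly in $N$,

$$
\int_0^TJ_q^N(F_t^N)\,dt\le C(1+T). \tag{4.1}
$$

If $k>2$ and $M_k(F_0)<\infty$, then (3.2) also gives

$$
M_k(F_T^N)+c\int_0^TJ_k^N(F_t^N)\,dt\le M_k(F_0)+CT. \tag{4.2}
$$

Let $\phi$ be bounded and $1$-Lipschitz. Then $|L^N\phi|\le C(Z\wedge N)^\gamma Z$. By (4.1), for $\rho\ge1$,

$$
\int_0^T\!\!\iint_{Z>\rho}|L^N_{ij}\phi|\,df^N_{i,t}\,df^N_{j,t}\,dt\le C(1+T)\rho^{1-q}. \tag{4.3}
$$

Consequently, for $t,\tau\le T$,

$$
|\langle F_t^N-F_\tau^N,\phi\rangle|\le C\rho^{1+\bar\gamma}|t-\tau|+C(1+T)\rho^{1-q}.
$$

The family $(F^N)$ is therefore equicontinuous in the bounded Lipschitz metric. It is tight by the energy bound. By the Arzelà–Ascoli theorem, along a sequence $N\to\infty$ we have $F_t^N\to F_t$ narrowly for every $t$, and $F$ is narrowly continuous.

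Lower semicontinuity and Fatou's lemma give $M_2(F_t)\le M_2(F_0)$. They also show that $F$ satisfies (4.1), (4.2) and hence (4.3) with $N=\infty$. In particular (1.1) holds.

For each $\theta$, the function $\int\Delta\phi\,d\omega$ is continuous in $(v,v_*)$ by Lemma 1(i), and it is bounded by $\theta|u|$. Hence $L\phi$ is continuous, and $L^N\phi\to L\phi$ locally uniformly. Together with the tail bound (4.3), this lets us pass to the limit in (1.2). Thus $F$ is a conservative weak solution. The conservation laws follow from Lemma 3.

## 5. The cost and its dual potentials

Fix $p$ as in part (b) of the theorem. Choose $q\in[p,2)$ such that

$$
p+\frac{p(\gamma-1)}{q-1}\le q+\gamma\qquad\text{for every }\gamma=\gamma_{ij}>1. \tag{5.1}
$$

This is possible because at $q=2$ the inequality becomes $(p-1)\gamma\le2$, which holds strictly.

Define a modified energy by

$$
e=2\chi^2-\chi^q.
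$$

Then $\chi^2\le e\le2\chi^2$ and $\Delta e=-\Delta\chi^q$.

Let $0\le\varepsilon\le1$. For two velocities $v,w$ of species $i$, put

$$
U=\langle v\rangle_i+\langle w\rangle_i,\qquad D=\sqrt{m_i}\,|v-w|+\varepsilon U,\qquad S=e_i(v)+e_i(w),
$$

$$
\ell_i(v,w)=\min(S,\,U^pD),\qquad h_i(v,w)=S-\ell_i(v,w)=(S-U^pD)_+.
$$

Since $U\ge2$ and $D\le2U$, we have

$$
U^2/2\le S\le2U^2,\qquad D\le2\ell_i. \tag{5.2}
$$

Define

$$
W_\varepsilon(F,G)=\sum_i\inf_{\pi\in\Pi(f_i,g_i)}\int\ell_i\,d\pi.
$$

Then $c\,\mathcal T_p\le W_0\le C\,\mathcal T_p$. By dominated convergence for each fixed coupling, $W_\varepsilon\downarrow W_0$ as $\varepsilon\downarrow0$. The only purpose of $\varepsilon$ is to make $h_i$ compactly supported. From now on $\varepsilon>0$.

We claim that

$$
h_i(v,w)>0\quad\Longrightarrow\quad \varepsilon U^{p-1}<2\ \text{ and }\ U\le C\min(\langle v\rangle_i,\langle w\rangle_i). \tag{5.3}
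$$

Indeed, $h_i>0$ implies $D/U<2U^{1-p}$, which gives the first bound. If $U^{p-1}\ge4$, it also gives $|\langle v\rangle_i-\langle w\rangle_i|\le D\le U/2$, so both brackets are at least $U/4$. If $U^{p-1}<4$, the second bound is immediate.

By (5.3), $h_i\le C\langle v\rangle_i^2$. For each $w$, the function $h_i(\cdot,w)$ is locally Lipschitz, and almost everywhere

$$
|\nabla_vh_i|\le C(U+U^{p-1}D+U^p)\,\mathbf 1_{h_i>0}\le C\langle v\rangle_i^p.
$$

Hence there is $C_0$, independent of $\varepsilon$ and $w$, such that each function $\alpha_i=h_i(\cdot,w)$ satisfies

$$
\begin{gathered}
0\le\alpha_i(v)\le C_0\langle v\rangle_i^2,\qquad \alpha_i(v)=0\ \text{ if }\varepsilon\langle v\rangle_i^{p-1}\ge2,\\
|\alpha_i(v)-\alpha_i(\bar v)|\le C_0\max(\langle v\rangle_i,\langle\bar v\rangle_i)^p\,|v-\bar v|.
\end{gathered} \tag{5.4}
$$

Let $\mathcal K$ be the set of all tuples $\alpha=(\alpha_i)$ satisfying (5.4). For fixed $\varepsilon$, these functions are uniformly Lipschitz and supported in a fixed ball. Thus $\mathcal K$ is compact in the uniform norm.

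Call $(\alpha,\tilde\alpha)\in\mathcal K^2$ *admissible* if $\alpha_i(v)+\tilde\alpha_i(w)\ge h_i(v,w)$ for all $i,v,w$. Equivalently, the functions $\phi=e-\alpha$ and $\tilde\phi=e-\tilde\alpha$ satisfy

$$
\phi_i(v)+\tilde\phi_i(w)\le\ell_i(v,w). \tag{5.5}
$$

When equality holds in (5.5), we call $(v,w)$ a *contact pair* of species $i$.

**Lemma 4.** *If $F,G\in\mathcal M$ have the same number densities, then*

$$
W_\varepsilon(F,G)=\max_{(\alpha,\tilde\alpha)\ \mathrm{admissible}}\ \langle F,e-\alpha\rangle+\langle G,e-\tilde\alpha\rangle.
$$

*Optimal couplings $\pi_i$ exist. For any maximizer, they are concentrated on contact pairs.*

*Proof.* Fix a species and drop its index. We use Kantorovich duality [V, Theorem 5.10] in the following form. Suppose that $f,g$ have equal finite mass, that $\ell\ge0$ is continuous, and that $\ell(v,w)\le e(v)+e(w)$ with $e\in L^1(f+g)$. Then

$$
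\min_{\pi\in\Pi(f,g)}\int\ell\,d\pi=\max\Big\{\int\phi\,df+\int\tilde\phi\,dg\Big\},
$$

where the maximum is over integrable $[-\infty,\infty)$-valued pairs satisfying (5.5). Both extrema are attained.

Take a maximizer and put $\alpha=e-\phi$ and $\tilde\alpha=e-\tilde\phi$. Then $\alpha(v)+\tilde\alpha(w)\ge h(v,w)\ge0$. Adding a constant to one function and subtracting it from the other, we may assume that both are nonnegative.

Replace $\alpha$ by $\sup_w(h(\cdot,w)-\tilde\alpha(w))_+$. Then replace $\tilde\alpha$ by $\sup_v(h(v,\cdot)-\alpha(v))_+$, using the new $\alpha$. Each replacement preserves the constraint and does not increase the function, so the pair remains optimal.

The conditions (5.4) are preserved by the maps $\alpha\mapsto(\alpha-r)_+$ with $r\in[0,\infty]$, and by suprema. Since $h$ is symmetric, both new functions satisfy (5.4). The last assertion follows by integrating (5.5) against an optimal coupling. ∎

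## 6. The key inequality

**Proposition 5.** *Let $(\alpha,\tilde\alpha)$ be admissible, and put $\phi=e-\alpha$ and $\tilde\phi=e-\tilde\alpha$. Let $(i,j)\in\mathcal A$. Let $(v,w)$ and $(v_*,w_*)$ be contact pairs of species $i$ and $j$. Write $U,D,S,\ell$ for the quantities attached to $(v,w)$, and $V,D_*,S_*,\ell_*$ for those attached to $(v_*,w_*)$. Then*

$$
\mathcal G:=L\phi(v,v_*)+L\tilde\phi(w,w_*)\le C\big(V^{q+\gamma}\ell+U^{q+\gamma}\ell_*\big),
$$

*with $C$ independent of $\varepsilon$, $\alpha$ and $\tilde\alpha$.*

*Proof.* By the symmetry between the two colliding particles, assume $V\le U$.

**Case 1: $\ell=S$.** Here we do not couple the collisions. The contact condition says that $\alpha_i(v)+\tilde\alpha_i(w)=0$, so both terms vanish. Since $\alpha_i(v')\ge0$,

$$
\Delta\phi\le-\Delta\chi^q+\alpha_j(v_*)-\alpha_j(v_*').
$$

We have

$$
\alpha_j(v_*)-\alpha_j(v_*')\le CY^p|v_*'-v_*|.
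$$

If $|v_*'-v_*|\le Y$, this follows from the Lipschitz bound in (5.4). Otherwise it follows from $\alpha_j(v_*)\le C_0Y^2$ and $\alpha_j(v_*')\ge0$. By (2.1) and (H), therefore,

$$
L\phi(v,v_*)\le-L\chi^q(v,v_*)+CY^pZ^{1+\gamma}. \tag{6.1}
$$

Let $K$ be given by Lemma 2 with $k=q$.

If $X<KY$, then by (2.2) the right side of (6.1) is at most $CY^{q+\gamma+1}$. Since $Y\le V\le U$, this is at most $CV^{q+\gamma}U^2$.

If $X\ge KY$, then by (3.1) the right side of (6.1) is at most

$$
-cX^{q+\gamma}+CY^pX^{1+\gamma}.
$$

For $\gamma\le1$ this is at most $CY^pX^2$. For $\gamma>1$ it is nonpositive unless $X^{q-1}\le CY^p$. In that event, (5.1) gives

$$
Y^pX^{1+\gamma}\le CX^2\,Y^{p+p(\gamma-1)/(q-1)}\le CX^2Y^{q+\gamma}.
$$

Thus $L\phi(v,v_*)\le CV^{q+\gamma}U^2$ in every case. The same argument applies to $L\tilde\phi(w,w_*)$. Since $U^2\le2S=2\ell$, Case 1 is proved.

**Case 2: $\ell=U^pD<S$.** Let $y=w-w_*$. Exchanging $(v,v_*,\phi)$ with $(w,w_*,\tilde\phi)$ if necessary, assume $|u|\le|y|$. If $y=0$, then $\mathcal G=0$, so assume $y\ne0$.

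Couple the two collisions as in Lemma 1(i). The rotation $R$ carries the uniform measure on the sphere of $\hat u^\perp$ to that on the sphere of $\hat y^\perp$. Hence $\mathcal G=\mathcal G_1+\mathcal G_2$, where

$$
\mathcal G_1=|u|^\gamma\iint(\Delta\phi+\Delta\tilde\phi)\,d\omega\,d\beta,\qquad
\mathcal G_2=(|y|^\gamma-|u|^\gamma)\iint\Delta\tilde\phi\,d\omega\,d\beta.
$$

Here $\Delta\tilde\phi$ refers to the collision of $(w,w_*)$.

*The coupled part $\mathcal G_1$.* Primes denote values after the coupled collision. By (5.5) and the contact conditions,

$$
\Delta\phi+\Delta\tilde\phi\le\ell'+\ell_*'-\ell-\ell_*.
$$

The two parts of Lemma 1 give

$$
U'\le aU+sV,\quad V'\le sU+V,\quad D'\le aD+sD_*,\quad D_*'\le sD+D_*.
$$

Put

$$
\mathcal R=U^{p-1}VD+U^p\ell_*.
$$

Using $V\le U$, the mean value theorem and $D_*\le2\ell_*$, we obtain

$$
\ell'\le(aU+sV)^p(aD+sD_*)\le a^{p+1}U^pD+Cs\mathcal R. \tag{6.2}
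$$

The mean value theorem also gives the two bounds

$$
(sU+V)^p\le s^pU^p+CU^{p-1}V,\qquad (sU+V)^p\le V^p+CsU^p.
$$

Multiplying the first by $sD$ and the second by $D_*$, we get

$$
\ell_*'\le(sU+V)^p(sD+D_*)\le s^{p+1}U^pD+V^pD_*+Cs\mathcal R. \tag{6.3}
$$

We claim that

$$
\ell_*'-\ell_*\le s^{p+1}U^pD+Cs\mathcal R. \tag{6.4}
$$

There are three possibilities.

- If $\ell_*=V^pD_*$, this is (6.3).
- If $V\le sU$, then $V^pD_*\le2sU^p\ell_*$, so (6.3) again implies (6.4).
- Otherwise $\ell_*=S_*$ and $sU<V$. The function $r\mapsto2r^2-r^q$ has derivative in $(0,4r]$ on $[1,\infty)$. Moreover $Y'\le Y+sX\le2V$, and the corresponding bound holds for $w_*'$. Hence $\ell_*'-\ell_*\le S_*'-S_*\le8sUV$. Since $\ell_*=S_*\ge V$, this is at most $8sU^p\ell_*$.

Now put

$$
\lambda=\int(1-a^{p+1}-s^{p+1})\,\beta(d\theta).
$$

This is finite by (H). It is positive because $p+1>2$, $a^2+s^2=1$ and $0<s<1$. Adding (6.2) and (6.4), and using $\ell=U^pD$, gives

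$$
\mathcal G_1\le-\lambda|u|^\gamma U^pD+CU^\gamma\mathcal R. \tag{6.5}
$$

*The difference of rates $\mathcal G_2$.* For $x\in[0,1]$ we have $1-x^\gamma\le(1+\gamma)(1-x)$. Hence

$$
0\le|y|^\gamma-|u|^\gamma\le C|y|^{\gamma-1}|u-y|\le C|y|^{\gamma-1}(D+D_*).
$$

By (5.4), (2.1) and $|\nabla e_i|\le C\langle\cdot\rangle_i$,

$$
|\Delta\tilde\phi|\le C\min\big(U^2,\ \theta|y|U^p\big).
$$

Let $\Theta(r)=\int\min(r,\theta)\,\beta(d\theta)$. By (H), this nondecreasing function is bounded and tends to $0$ as $r\to0$. Since $|y|\le CU$,

$$
\mathcal G_2\le CU^{p+\gamma}(D+D_*)\,\Theta\big(U^{2-p}/|y|\big). \tag{6.6}
$$

*Absorption.* Adding (6.5) and (6.6) yields

$$
\mathcal G\le-\lambda|u|^\gamma U^pD+CU^{p+\gamma}D\Big[\frac VU+\Theta\Big(\frac{U^{2-p}}{|y|}\Big)\Big]+CU^{p+\gamma}\ell_*. \tag{6.7}
$$

The last term is at most $CU^{q+\gamma}\ell_*$. It remains to bound the first two.

Suppose that $U\ge K'V$, with $K'$ large. By (5.3), $X\ge cU\ge K_0Y$. Then (2.3) gives $|y|\ge|u|\ge cU$, with $c$ independent of $K'$. Since also $U\ge K'$, the first two terms of (6.7) add up to at most

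$$
U^{p+\gamma}D\Big[-c\lambda+\frac C{K'}+C\,\Theta\big(C(K')^{1-p}\big)\Big].
$$

Because $p>1$, we can fix $K'$ so large that this is nonpositive.

If instead $U<K'V$, discard the first term of (6.7). The second is at most $CU^{p+\gamma}D=CU^\gamma\ell\le CV^{\gamma}\ell$. This completes Case 2. ∎

## 7. Stability and uniqueness

Let $F,G$ be as in part (b), and fix $\varepsilon>0$.

Identity (1.2) holds for $\phi=e-\alpha$ whenever $\alpha\in\mathcal K$. Indeed, it holds for $\alpha$ by definition and for $\chi^q$ by Lemma 3. It holds for $\chi^2$ because $\Delta\chi^2=0$ and the energy is conserved.

Define functions on $\mathcal K$ by

$$
\Phi_F(t)(\alpha)=\langle F_t,e-\alpha\rangle,\qquad \Psi_F(t)(\alpha)=\langle Q(F_t),e-\alpha\rangle.
$$

Uniformly in $\alpha\in\mathcal K$ we have $|\Delta(e-\alpha)|\le C_\varepsilon\theta Z^q$. Whenever $J_q(F_t)<\infty$, dominated convergence therefore gives $\Psi_F(t)\in C(\mathcal K)$, with norm at most $C_\varepsilon J_q(F_t)$.

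The space $C(\mathcal K)$ is separable, and $t\mapsto\Psi_F(t)(\alpha)$ is measurable for each $\alpha$. By (3.3), $\Psi_F$ is locally Bochner integrable, and

$$
\Phi_F(t)=\Phi_F(0)+\int_0^t\Psi_F(\tau)\,d\tau\qquad\text{in }C(\mathcal K).
$$

By the Lebesgue differentiation theorem for Bochner integrals, $\Phi_F'(t)=\Psi_F(t)$ in $C(\mathcal K)$ for almost every $t$. The same statements hold for $G$.

By Lemma 4,

$$
W(t):=W_\varepsilon(F_t,G_t)=\max_{(\alpha,\tilde\alpha)\ \mathrm{admissible}}\ \Phi_F(t)(\alpha)+\Phi_G(t)(\tilde\alpha).
$$

The admissible set does not depend on $t$, so $W$ is locally absolutely continuous.

Fix $t>0$ such that $W$ is differentiable at $t$, $J_q(F_t)+J_q(G_t)<\infty$, $\Phi_F'(t)=\Psi_F(t)$ and $\Phi_G'(t)=\Psi_G(t)$. Almost every $t$ has these properties. Take a maximizer $(\alpha,\tilde\alpha)$ and optimal couplings $\pi_i$ at this time. The function

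$$
\tau\mapsto W(\tau)-\Phi_F(\tau)(\alpha)-\Phi_G(\tau)(\tilde\alpha)
$$

is nonnegative and vanishes at $\tau=t$, so its derivative there is zero. With $\phi=e-\alpha$ and $\tilde\phi=e-\tilde\alpha$, this says

$$
W'(t)=\frac12\sum_{(i,j)\in\mathcal A}\iint\Big[L_{ij}\phi(v,v_*)+L_{ij}\tilde\phi(w,w_*)\Big]\,\pi_i(dv,dw)\,\pi_j(dv_*,dw_*).
$$

The couplings are concentrated on contact pairs, so Proposition 5 gives

$$
W'(t)\le C\big(J_q(F_t)+J_q(G_t)\big)\,W(t).
$$

By Gronwall's lemma and (3.3),

$$
W_\varepsilon(F_t,G_t)\le e^{C(1+t)}\,W_\varepsilon(F_0,G_0),
$$

with $C$ independent of $\varepsilon$. Letting $\varepsilon\downarrow0$ proves (b).

If $F_0=G_0$, then $\mathcal T_p(F_t,G_t)=0$, so $F_t=G_t$. An exponent $p$ as in (b) always exists. Together with Section 4, this proves (a). ∎

## 8. Moment generation and densities

*Proof of (c).* Suppose first that $F_0$ has compact support. By uniqueness, $F$ is the solution constructed in Section 4, so it satisfies (4.2) with $N=\infty$. By (2.2), identity (1.2) then holds for $\chi^k$.

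Since $\gamma_*>0$, Hölder's inequality gives

$$
J_k\ge M_{k+\gamma_*}\ge M_2^{-\gamma_*/(k-2)}M_k^{1+\gamma_*/(k-2)}.
$$

Hence (3.2) yields, almost everywhere,

$$
\frac{d}{dt}M_k(F_t)\le-c\,M_k(F_t)^{1+\gamma_*/(k-2)}+C.
$$

Comparison with the corresponding ordinary differential equation proves (c). The constant depends on the data only through the $n_i$ and a bound for $M_2$.

For general $F_0$, let $F_0^\rho$ be its image under the nearest-point projection onto the ball $\{|v|\le\rho\}$. This preserves the $n_i$ and does not increase $M_2$. By dominated convergence, $\mathcal T_p(F_0^\rho,F_0)\to0$ as $\rho\to\infty$. By (b), the corresponding solutions converge narrowly to $F_t$ at every time. The bound passes to the limit by lower semicontinuity. ∎

*Proof of (d).* In the cutoff case, the measure $\Gamma$ from the proof of Lemma 3 is finite by (3.3). Thus (1.2) is an identity between finite measures and holds for all bounded Borel $\phi$. It also shows that $F$ is continuous in total variation.

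Choose a Lebesgue-null Borel set $B$ that carries the singular parts of all $f_{i,t}$ with $t$ rational. By continuity in total variation, it carries them for every $t$. In particular, the restriction of $f_{i,t}$ to the complement of $B$ is absolutely continuous.

Fix $v_*$ and $\theta$, and let $u$ be a standard Gaussian vector. The vectors $v'-v_*$ and $v_*'-v_*$ have rotation-invariant laws, and their lengths are $a|u|$ and $s\sqrt{m_i/m_j}\,|u|$. They are therefore nondegenerate Gaussian vectors. It follows that $v',v_*'\notin B$ for Lebesgue-almost every $v$ and almost every $\omega$. The same holds with the roles of $v$ and $v_*$ exchanged.

Consequently, for $\Gamma$-almost every collision, either $v,v_*\in B$ or $v',v_*'\notin B$. In both cases $\Delta\mathbf 1_B\le0$. Hence

$$
\sum_if_{i,t}(B)\le\sum_if_{i,0}(B)=0,
$$

so $F\in C([0,\infty);L^1)$. Since $M_2$ is constant, Scheffé's lemma gives $F\in C([0,\infty);L^1_2)$.

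If $\gamma_*>0$, then (c) and interpolation give $F\in C((0,\infty);L^1_k)$ for every $k$. In the cutoff case, $Q$ is a bounded quadratic map from $L^1_{k+\bar\gamma}$ to $L^1_k$, by (2.1) and the preceding null-set argument. Therefore $F\in C^1((0,\infty);L^1_k)$. ∎
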